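# The dynamical André–Oort conjecture and unlikely intersections for rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when finitely many marked points in algebraic families of rational maps are simultaneously preperiodic on a Zariski dense set of parameters. The parameter space may have any dimension. This proves the dynamical André–Oort conjecture of Baker and DeMarco in all dimensions, and the relative dynamical Manin–Mumford conjecture of DeMarco and Mavraki for split maps. It also proves the conjecture of DeMarco and Mavraki that a general pair of rational maps of degree $d$ has at most $4d-1$ common preperiodic points.

## 1. Introduction

### 1.1. Results

Let $V$ be an irreducible subvariety of the moduli space $M_d$ of rational maps of degree $d\ge2$. Choose a family $f$ with marked critical points $c_1,\dots,c_{2d-2}$ over an irreducible variety $S$ dominating $V$, and regard it over $\overline{\mathbb C(S)}$. Call $c_i$ and $c_j$ *related* if $(c_i,c_j)$ lies on a curve that is preperiodic under $f\times f$.

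**Theorem A (dynamical André–Oort).** *The following are equivalent.*

(a) *Postcritically finite maps are Zariski dense in $V$.*

(b) *Among any $\dim V+1$ of the critical points, one is preperiodic or two are related.*

*If $V$ is defined over $\overline{\mathbb Q}$, they are also equivalent to:*

(c) *For every $\varepsilon>0$, the maps with $\sum_i\hat h_f(c_i)<\varepsilon$ are Zariski dense in $V$.*

**Theorem B.** *Let $d,e\ge2$. For all $(f,g)$ in a nonempty Zariski open subset of $\mathrm{Rat}_d\times\mathrm{Rat}_e$ defined over $\mathbb Q$,*
$$|\mathrm{Preper}(f)\cap\mathrm{Preper}(g)|\le 2d+2e-1.$$

For $d=e$ this is [DM24, Conjecture 1.3], and the bound is optimal by [DM24, Corollary 1.6].

Both theorems follow from one general statement. A *marked family* over a smooth irreducible complex variety $S$ is a morphism $(f,a):S\to\mathrm{Rat}_d\times\mathbb P^1$, with $d\ge2$. Consider a system of marked families $(f_i,a_i)$, $1\le i\le n$, of arbitrary degrees $d_i$, with bifurcation currents $T_i$. For $I\subset\{1,\dots,n\}$, let $\delta(I)$ be the dimension of the image of $S$ in $\prod_{i\in I}\big((\mathrm{Rat}_{d_i}\times\mathbb P^1)/\mathrm{PGL}_2\big)$.

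A rational map has one of three *types*: multiplicative (conjugate to $z^{\pm d}$ or to $\pm$ a Chebyshev polynomial), Lattès, or non-exceptional. Maps of the first two types are *exceptional*. For these there is a nonconstant morphism $\pi:\mathbf G\to\mathbb P^1$, with $\mathbf G=\mathbb G_m$ or an elliptic curve, through which the map lifts to an isogeny followed by a torsion translation.

The system is *dependent* if one of the following holds over $\overline{\mathbb C(S)}$, and *independent* otherwise.

- **(R1)** Some $a_i$ is preperiodic for $f_i$.
- **(R2)** For some $i\ne j$ with $f_i,f_j$ non-exceptional, $(a_i,a_j)$ lies on an irreducible curve preperiodic under $f_i^k\times f_j^l$, for some $k,l\ge1$.
- **(R3)** The marked points of the exceptional maps have lifts $\tilde a_i\in\mathbf G_i$ such that $(\tilde a_i)_i$ lies in a proper algebraic subgroup of $\prod\mathbf G_i$.

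Each such relation makes one of the preperiodicity conditions redundant, so the independent case is the essential one.

**Theorem C.** *For an independent system the following are equivalent.*

1. *The parameters $s$ at which every $a_i(s)$ is preperiodic for $f_{i,s}$ are Zariski dense in $S$.*
2. *$T_1\wedge\dots\wedge T_n\neq0$.*
3. *$\delta(I)\ge|I|$ for every $I\subset\{1,\dots,n\}$.*

*If the system is defined over $\overline{\mathbb Q}$, they are also equivalent to:*

4. *For every $\varepsilon>0$, the $s\in S(\overline{\mathbb Q})$ with $\sum_i\hat h_{f_{i,s}}(a_i(s))<\varepsilon$ are Zariski dense.*

This gives the conjecture of [DM26a] for split maps. Let $\Phi=(f_1,\dots,f_n)$ be a family of maps of one degree over a variety $B$, with Green current $\hat T_\Phi$. A subvariety of $B\times(\mathbb P^1)^n$ is *special* exactly when preperiodic points are Zariski dense in its geometric generic fibre (see [DM26b, §1.1]).

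**Corollary D.** *Let $\mathcal X\subset B\times(\mathbb P^1)^n$ be irreducible and flat over $B$. Let $r$ be the least relative dimension of a special subvariety containing $\mathcal X$. Then the $\Phi$-preperiodic points are Zariski dense in $\mathcal X$ if and only if $\hat T_\Phi^{\wedge r}\wedge[\mathcal X]\ne0$.*

### 1.2. Previous results

Theorem A was conjectured by Baker and DeMarco [BD]. The implication (b)⇒(a) is the easier one; see [De, §6]. For $\dim V=1$ the conjecture was proved by Favre and Gauthier [FG] for polynomials, and by Ji and Xie [JX] in general, including (c). To our knowledge it was open for $\dim V\ge2$, even for polynomials.

DeMarco and Mavraki [DM24] proved Theorem B for $d=e$ with an unspecified constant. DeMarco, Krieger and Ye conjectured a uniform bound for all pairs with different sets of preperiodic points. That conjecture was recently proved by DeMarco–Mavraki [DM26b] and by Ji–Yap [JY]. These results do not identify the generic constant.

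Density criteria of the kind in Theorem C were known in the following cases:

- constant maps [GNY];
- Lattès maps [MZ, GH, Kü];
- two polynomial families over a curve defined over $\overline{\mathbb Q}$ [FG];
- critical points over a curve [JX];
- sufficiently high fibre powers of a family of subvarieties [MS, DM24, DM26b].

Theorem C is new already for two arbitrary marked points over a curve. The "if" part of Corollary D is proved in [DM26a].

### 1.3. Method

As in [BD, GNY, MS], arithmetic equidistribution shows that certain measures are proportional. Our main new tool is a purely complex-analytic rigidity theorem for these measures.

**Theorem E.** *Let $(f_i,a_i)$, $0\le i\le m$, be marked families over $S$, where $m=\dim S\ge1$. Suppose that on some Euclidean open set, for some $c>0$,*
$$T_0\wedge T_2\wedge\dots\wedge T_m=c\,T_1\wedge T_2\wedge\dots\wedge T_m\neq0 .$$
*Then $f_0$ and $f_1$ have the same type. If they are non-exceptional, then $(f_0,a_0)$ and $(f_1,a_1)$ satisfy (R2).*

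Like Ji and Xie, we use the similarity between parameter space and phase space, which goes back to Tan Lei, to produce local symmetries of Julia sets. They work at typical parameters for the bifurcation measure. We work at parameters where the marked points fall into hyperbolic Cantor sets. There the identity of measures can be restricted to hypersurfaces, one dimension at a time (§3). Uniform expansion then turns an asymptotic relation between two orbits into an exact one (§4).

The second ingredient is a Hodge index argument (§5). It handles the systems to which equidistribution does not apply directly.

## 2. Preliminaries

### 2.1. Currents

Let $(f,a)$ be a holomorphic marked family of degree $d$ over a complex manifold $U$, and put $a^{(j)}(s)=f_s^j(a(s))$. The Green current $\hat T_f$ on $U\times\mathbb P^1$ is closed and positive, with continuous local potentials. Its restriction to $\{s\}\times\mathbb P^1$ is the measure of maximal entropy $\mu_{f_s}$. This measure has no atoms, and its support is the Julia set $J(f_s)$.

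The bifurcation current $T=T_{f,a}=(\mathrm{id},a)^*\hat T_f$ satisfies
$$(\mathrm{id},a^{(j)})^*\hat T_f=d^jT,\qquad T=\lim_j d^{-j}(a^{(j)})^*\omega_{FS},\qquad T\wedge T=0. \tag{2.1}$$

By a *product* $\Theta$ we mean a wedge product, possibly empty, of closed positive $(1,1)$-currents with continuous local potentials. We use the following standard facts of Bedford–Taylor theory.

- Products can be pulled back by holomorphic maps, by pulling back the potentials. They are continuous under locally uniform convergence of the potentials.
- On closed positive currents, $R\mapsto\Theta\wedge R$ is weakly continuous and commutes with averaging.
- Products give no mass to nowhere dense analytic sets. For a hypersurface $Y$, the current $\Theta\wedge[Y]$ is the extension by zero of $\Theta|_{Y_{\rm reg}}$.

### 2.2. Algebraic reductions

Each of (R1)–(R3), and the property of having a given exceptional type, is a countable union of first-order conditions on coefficients. So these properties can be tested in any algebraically closed field containing the coefficients. In particular, if the system is defined over a countable algebraically closed field $k\subset\mathbb C$, they can be tested at any *$k$-generic* point of $S(\mathbb C)$. This means a point lying on no proper subvariety defined over $k$.

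Independence and conditions (1)–(4) are unaffected by shrinking $S$, by dominant base change, and by conjugating each $(f_i,a_i)$ separately.

After a generically finite base change and conjugation, we may assume that $0,1,\infty$ are periodic for every $f_i$. The image of $(f_i,a_i)$ then meets each conjugacy class in a finite set. We may next replace $S$ by a dense open subset of its image in $\prod_i(\mathrm{Rat}_{d_i}\times\mathbb P^1)$. We choose this subset smooth, affine, and contained in a product of standard affine charts. We call the resulting system *reduced*.

For a reduced system, $\dim S=\delta(\{1,\dots,n\})$. Moreover, $(f_i,a_i)$ is isotrivial (constant up to conjugacy) on an irreducible subvariety only if it is constant there.

**Lemma 2.1.** *Let $C\subset\mathbb P^1\times\mathbb P^1$ be an irreducible curve preperiodic under $F^k\times G^l$.*

(i) *Every component of $(F^i\times G^j)^{-1}(C)$ is preperiodic under $F^k\times G^l$.*

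(ii) *Suppose $C$ contains a point with neither coordinate preperiodic. Then $C$ and its forward images are finite over both factors, and $\deg F^k=\deg G^l$. A point of $C$ with one preperiodic coordinate has both coordinates preperiodic. The curve $C$ is defined over every algebraically closed field of definition of $F$ and $G$.*

*Proof.* (i) The forward images of such a component are components of the preimage of the finite orbit of $C$.

(ii) The constant coordinate of a vertical or horizontal preperiodic curve is preperiodic. So $C$ is neither vertical nor horizontal, and the same holds for its images. Computing the degree of the return map of a periodic image through both projections gives $\deg F^k=\deg G^l$. If one coordinate of a point of $C$ is preperiodic, the orbit of that point lies in finitely many finite fibres. Hence $C$ contains infinitely many preperiodic points, which gives the last assertion. ∎

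### 2.3. Results quoted from the literature

**(Q1)** (DeMarco [De, Theorem 1.4]; see [DM24, §2.6].) For an algebraic marked family, $T_{f,a}=0$ if and only if $a$ is preperiodic or $(f,a)$ is isotrivial.

**(Q2)** (Zdunik [Zd].) A rational map $F$ is exceptional if and only if $\mu_F$ and $J(F)$ have the same Hausdorff dimension. The common value is then $1$ for the multiplicative type and $2$ for Lattès maps.

**(Q3)** (Levin [Le]; see [DFG, Theorem 2.1].) Let $G$ be non-exceptional, and let $W$ be a domain meeting $J(G)$. There is no sequence of distinct holomorphic maps $\tau_j:W\to\mathbb P^1$ that converges to a nonconstant map and has each $\tau_j^*\mu_G$ equal to a positive multiple of $\mu_G|_W$.

**(Q4)** (Dujardin–Favre–Gauthier [DFG, Theorem A].) Let $F,G$ be non-exceptional, and let $W$ be a domain meeting $J(F)$. Let $\tau:W\to\mathbb P^1$ be holomorphic, with $\tau^*\mu_G$ a positive multiple of $\mu_F|_W$. Suppose $\tau$ maps some repelling periodic point of $F$ to a preperiodic point of $G$. Then the graph of $\tau$ lies on an irreducible algebraic curve preperiodic under some $F^k\times G^l$ with $k,l\ge1$.

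**(Q5)** (Yuan–Zhang [YZ].) Consider a system defined over a number field $L\subset\mathbb C$, and positive integers $t_i$ with $\mu=(\sum t_iT_i)^{\wedge\dim S}\neq0$. Let $s_k\in S(\overline{\mathbb Q})$ be a sequence with finitely many terms in each proper subvariety, such that $\sum_i\hat h_{f_{i,s_k}}(a_i(s_k))\to0$. Then the Galois orbits of the $s_k$ over $L$ equidistribute to $\mu/\mu(S)$.

This is [YZ, Theorem 5.4.3] for $\overline{\mathcal L}=\sum t_i\,a_i^*\overline{\mathcal O(1)}_{f_i}$. That adelic line bundle is nef by Theorem 6.1.1, has positive degree by Lemma 5.4.4, and gives $S$ height zero by Theorem 5.3.3 of [YZ].

**(Q6)** (Zhang [Zh].) An irreducible subvariety of $\mathbb G_m^g$ over $\overline{\mathbb Q}$ whose points of height $<\varepsilon$ are Zariski dense for every $\varepsilon>0$ is a torsion translate of a subtorus.

**(Q7)** Let $\tilde a$ be a section of a fibre product of $g$ families of elliptic curves over $S$. Suppose it lies in no proper algebraic subgroup of the geometric generic fibre.

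- If the data are defined over $\overline{\mathbb Q}$ and the parameters where $\tilde a$ has Néron–Tate height $<\varepsilon$ are Zariski dense for every $\varepsilon>0$, then $\dim S\ge g$ (Kühne [Kü]).
- If the parameters where $\tilde a$ is torsion are Zariski dense, then the Betti map of $\tilde a$ has generic real rank $2g$ (Gao–Habegger [GH, Theorem 1.3]). Equivalently, the $g$ Betti forms pulled back by $\tilde a$ have nonzero wedge product.

## 3. Leaves

Let $(f,a)$ be a holomorphic marked family of degree $d$ over a connected complex manifold $U$, and let $T=T_{f,a}$.

Every parameter has a connected neighbourhood $U_0$ carrying the following data. There are a round disc $D$ in an affine coordinate, an integer $\ell\ge1$, and two inverse branches $h_{0,s},h_{1,s}:D\to D$ of $f_s^\ell$, holomorphic in $s\in U_0$. Their images lie in fixed disjoint compact sets $\Lambda_0,\Lambda_1\subset D$, and for some $\kappa>0$,
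$$\kappa|z-z'|\le|h_{i,s}(z)-h_{i,s}(z')|\le\tfrac12|z-z'|. \tag{3.1}$$

To construct these data, centre a small disc $D$ at a repelling periodic point that lies on no critical orbit. One branch follows its cycle backwards for a long time. The other does the same and then follows a backward orbit to a different point of $D$. Both are univalent near $\overline D$ and persist under perturbation.

Put $\Lambda=\Lambda_0\cup\Lambda_1$, and let $\theta$ be the shift on $\{0,1\}^{\mathbb N}$. For a sequence $\alpha$ set
$$H^\alpha_{k,s}=h_{\alpha_1,s}\circ\dots\circ h_{\alpha_k,s},\qquad \gamma_\alpha(s)=\lim_k H^\alpha_{k,s}(z).$$
The function $\gamma_\alpha$ is holomorphic, $\gamma_\alpha(s)\in\Lambda\cap J(f_s)$, and $f_s^\ell(\gamma_\alpha(s))=\gamma_{\theta\alpha}(s)$. If $\alpha$ and $\beta$ first differ in place $k+1$, then
$$C^{-1}\kappa^k\le|\gamma_\alpha-\gamma_\beta|\le C2^{-k}\quad\text{on }U_0. \tag{3.2}$$

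A *leaf* of $(f,a)$ with *itinerary* $\alpha$ is a connected, locally closed, smooth hypersurface of such a $U_0$ along which $a^{(p)}-\gamma_\alpha$ vanishes with nonzero differential, for some $p\ge0$. If $\dim U=1$, a leaf is a point.

Call $\alpha$ *aperiodic* if $(\theta^k\alpha)_k$ accumulates at no eventually periodic sequence. Every cylinder contains uncountably many aperiodic sequences, for instance those with a Sturmian tail.

The next lemma uses an averaging idea of Dujardin [Du] and a perturbation argument as in [BLS, Lemma 6.4].

**Lemma 3.1.** *Let $\Theta$ be a product with $T\wedge\Theta\ne0$. Then there is a leaf $Y$ with $\Theta|_Y\neq0$. We may require in addition either one of the following:*

(i) *its itinerary is eventually periodic;*

(ii) *its itinerary is aperiodic, and $Y$ is contained in no member of a given countable family of proper analytic subsets of $U$.*

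*Proof.* Choose $U_0$ meeting the support of $T\wedge\Theta$. Let $d\alpha$ be the uniform Bernoulli measure and $[\cdot,\cdot]$ the chordal distance. By (3.2), the set of $\alpha$ with $[z,\gamma_\alpha(s)]<\epsilon$ has measure $O(\epsilon^b)$ for some $b>0$, uniformly in $z$ and $s$. So $\int\log[z,\gamma_\alpha(s)]\,d\alpha$ is bounded on $U_0\times\mathbb P^1$.

Let $Z_{p,\alpha}$ be the divisor $\{a^{(p)}=\gamma_\alpha\}$. For each $p$ it is defined for all but at most one $\alpha$. The Poincaré–Lelong formula gives
$$[Z_{p,\alpha}]=(a^{(p)})^*\omega_{FS}+\gamma_\alpha^*\omega_{FS}+dd^c\log[a^{(p)},\gamma_\alpha].$$
Hence $d^{-p}\int[Z_{p,\alpha}]\,d\alpha\to T$. It follows that $\Theta\wedge[Z_{p,\alpha}]\ne0$ for some $p$ and $\alpha$.

Choose a point in the support of this current at which the reduced divisor is smooth. On a coordinate polydisc $(y,w)$ centred there, $a^{(p)}-\gamma_\alpha=w^\nu$ for some $\nu\ge1$. For $\beta\ne\alpha$, the function $\gamma_\beta-\gamma_\alpha$ has no zeros, so it equals $\eta_\beta^\nu$ with $\eta_\beta$ holomorphic and nowhere zero. Thus
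$$a^{(p)}-\gamma_\beta=\prod_{\zeta^\nu=1}(w-\zeta\eta_\beta).$$

As $\beta\to\alpha$, we have $\eta_\beta\to0$ uniformly. By Rouché's theorem, $w-\eta_\beta(y,w)$ then has exactly one zero, a simple one, for each $y$. These zeros form a graph $Y_\beta$ that tends to $\{w=0\}$. The other factors do not vanish on $Y_\beta$, so $Y_\beta$ is a leaf. By continuity, $\Theta|_{Y_\beta}\ne0$ for all $\beta\neq\alpha$ close to $\alpha$.

Eventually periodic sequences are dense, which gives (i). The $Y_\beta$ are pairwise disjoint irreducible hypersurfaces of the polydisc. So a proper analytic subset contains at most countably many of them, which gives (ii). ∎

**Rescaling near a leaf.** Let $Y$ be a leaf, defined by $a^{(p)}=\gamma_\alpha$. Near any point of $Y$ take coordinates $s=(y,w)$ with $w=a^{(p)}-\gamma_\alpha$, where $y$ ranges over an open set $Y'\subset Y$. For $z\in D$, the equation
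$$a^{(p)}(s)=H^\alpha_{k,s}(z) \tag{3.3}$$
reads $w=H^\alpha_{k,s}(z)-\gamma_\alpha(s)$. The right side is uniformly $O(2^{-k})$.

By Rouché's theorem, for large $k$ and each $(y,z)\in Y'\times D$ there is a unique solution $s=\psi_k(y,z)$ with first coordinate $y$. The map $\psi_k$ is holomorphic, and $\psi_k(y,z)\to(y,0)$ uniformly.

Put $p_k=p+k\ell$. Then $a^{(p_k)}(\psi_k(y,z))=z$. So $\psi_k$ is an open embedding, and (2.1) gives
$$d^{p_k}\psi_k^*T=(\psi_k,z)^*\hat T_f\longrightarrow\hat T_f|_{Y'\times D}, \tag{3.4}$$
with locally uniform convergence of potentials.

**Lemma 3.2.** *If $\Theta,\Theta'$ are products with $T\wedge\Theta=c\,T\wedge\Theta'$, then $\Theta|_Y=c\,\Theta'|_Y$ on every leaf $Y$.*

*Proof.* Pull the identity back by $\psi_k$, multiply by $d^{p_k}$, and let $k\to\infty$. With $\mathrm{pr}:Y'\times D\to Y'$ the projection, we get
$$\hat T_f\wedge\mathrm{pr}^*(\Theta|_Y)=c\,\hat T_f\wedge\mathrm{pr}^*(\Theta'|_Y).$$
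Take a test function $\chi\ge0$ on $D$ that is positive on $\Lambda$. Multiply by $\chi(z)$ and push forward to $Y'$. This gives $\varphi\,\Theta|_Y=c\,\varphi\,\Theta'|_Y$, where $\varphi(y)=\int\chi\,d\mu_{f_y}$. The function $\varphi$ is continuous and positive, so it can be cancelled. ∎

**Lemma 3.3.** *Suppose an algebraic system over $S$ has $T_1\wedge\dots\wedge T_n\ne0$. Let $Z_0\subset S$ be a nonempty affine open set. There are smooth irreducible affine locally closed subvarieties $Z_0\supset Z_1\supset\dots\supset Z_n$, with $Z_l$ of codimension $l$, such that on $Z_l$ the points $a_1,\dots,a_l$ are preperiodic and $T_{l+1}\wedge\dots\wedge T_n\ne0$.*

*Proof.* Apply Lemma 3.1(i) to $(f_l,a_l)$ on $Z_{l-1}$. The leaf lies in an algebraic set $\{a_l^{(i)}=a_l^{(j)}\}$ with $i\ne j$. This set is proper because $T_l\ne0$ on $Z_{l-1}$. Let $Z_l$ be a smooth affine dense open subset of the Zariski closure of the leaf. ∎

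## 4. Proof of Theorem E

**Proposition 4.1.** *Let $(f,a)$ and $(g,b)$ be holomorphic marked families of degrees $d$ and $e$ over a Riemann surface, with $T_{g,b}=c\,T_{f,a}$ and $c>0$. Let $s_0$ be a leaf of $(f,a)$ with aperiodic itinerary $\alpha$. Then $F=f_{s_0}$ and $G=g_{s_0}$ have the same type. If they are non-exceptional, then $(a(s_0),b(s_0))$ lies on an irreducible curve preperiodic under some $F^k\times G^l$ with $k,l\ge1$.*

*Proof.* We use the maps $\psi_k$ of §3. They are now defined on $D$ and tend to the constant $s_0$. Let $q_k$ be the least integer with $e^{q_k}\ge d^{p_k}$, and put
$$\sigma_k=b^{(q_k)}\circ\psi_k:D\to\mathbb P^1 .$$
By (2.1) and (3.4),
$$(\psi_k,\sigma_k)^*\hat T_g=c_k\,(\psi_k,\mathrm{id})^*\hat T_f,\qquad c\le c_k\le ce, \tag{4.1}$$
and $(\psi_k,\mathrm{id})^*\hat T_f\to\mu_F|_D$.

*Step 1: the sequence $(\sigma_k)$ is normal.* We argue as in [DFG, Lemma 2.3]. Suppose it is not. By Zalcman's lemma, along a subsequence there are $z_k\to z_*\in D$ and $r_k\to0$ such that $\sigma_k(z_k+r_k\zeta)$ converges to a nonconstant map $\chi:\mathbb C\to\mathbb P^1$.

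Pull (4.1) back by $\zeta\mapsto z_k+r_k\zeta$. The left side tends to $\chi^*\mu_G$, which is nonzero by Picard's theorem. The right side tends to $0$, because $\mu_F(\{z_*\})=0$. This is a contradiction.

Let $\mathcal F$ be the compact set of limit functions of $(\sigma_k)$. By (4.1), for each $\tau\in\mathcal F$ the measure $\tau^*\mu_G$ is a positive multiple of $\mu_F|_D\neq0$. In particular $\tau$ is nonconstant, and it is injective on some disc meeting $J(F)$.

The Hausdorff dimensions of a Julia set and of its maximal entropy measure can be computed in any open set meeting the Julia set, since an iterate of that open set covers it. So these two dimensions agree for $F$ and $G$. By (Q2), the maps have the same type. From now on assume they are non-exceptional.

*Step 2: the limit functions satisfy an exact recursion.* The set $\mathcal F$ is finite. Otherwise distinct elements $\tau_j$ would converge to some $\tau\in\mathcal F$. Composing them with a local inverse of $\tau$ near a point of $J(G)$ would contradict (Q3).

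Choose $\tau_k\in\mathcal F$ with $[\sigma_k,\tau_k]\to0$ locally uniformly. Let $z\in D$ and $s=\psi_{k+1}(z)$. Uniqueness in (3.3) gives $s=\psi_k(h_{\alpha_{k+1},s}(z))$. Hence
$$\sigma_{k+1}(z)=g_s^{\,q_{k+1}-q_k}\big(\sigma_k(h_{\alpha_{k+1},s}(z))\big).$$
Here $s\to s_0$ uniformly, and the quadruple $(\tau_k,\tau_{k+1},\alpha_{k+1},q_{k+1}-q_k)$ takes finitely many values. Pass to the limit along each value that occurs infinitely often. Writing $h_i=h_{i,s_0}$, we obtain for all large $k$
$$\tau_{k+1}=G^{\,q_{k+1}-q_k}\circ\tau_k\circ h_{\alpha_{k+1}}. \tag{4.2}$$

*Step 3: for large $k$, the graph of $\tau_k$ lies on a preperiodic curve.* There is $k'>k$ with $\tau_{k'}=\tau_k$ and $q_{k'}>q_k$. By (4.2),
$$\tau_k=G^{\,q_{k'}-q_k}\circ\tau_k\circ h,$$
where $h$ is a composition of the $h_i$. The fixed point of $h$ is a repelling periodic point of $F$, and $\tau_k$ maps it to a periodic point of $G$. So (Q4) applies.

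*Step 4: uniform local injectivity.* Put
$$x_k=a^{(p_k)}(s_0)=\gamma_{\theta^k\alpha}(s_0)\in\Lambda .$$
We claim that there is $\epsilon>0$ such that, for all large $k$, the map $\tau_k$ is injective on the disc $B_k\Subset D$ of centre $x_k$ and radius $\epsilon$.

If not, then along a subsequence $\tau_k=\tau$ is fixed, $\theta^k\alpha\to\beta$, and $\gamma_\beta(s_0)$ is a critical point of $\tau$. Fix $i\ge1$. For large $k$ in the subsequence, (4.2) gives
$$\tau_{k+i}=G^{\,q_{k+i}-q_k}\circ\tau\circ H^\beta_{i,s_0}.$$
Therefore $\gamma_{\theta^i\beta}(s_0)$ is a critical point of a member of $\mathcal F$. Only finitely many such critical points lie in $\Lambda$. So $\beta$ is eventually periodic, contradicting the aperiodicity of $\alpha$.

*Step 5: the orbit lands on these graphs.* Put $y_k=b^{(q_k)}(s_0)$. Since $\psi_k(x_k)=s_0$, we have $y_k=\sigma_k(x_k)$. Hence $[y_k,\tau_k(x_k)]\to0$. So for large $k$ there is a unique $x_k'\in B_k$ with $\tau_k(x_k')=y_k$, and $x_k'-x_k\to0$.

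By (3.1), $h_{\alpha_{k+1}}(B_{k+1})$ contains the disc of radius $\kappa\epsilon$ about $x_k=h_{\alpha_{k+1}}(x_{k+1})$. For large $k$ we can thus write $x_k'=h_{\alpha_{k+1}}(x'')$ with $x''\in B_{k+1}$. By (4.2),
$$\tau_{k+1}(x'')=G^{\,q_{k+1}-q_k}(y_k)=y_{k+1},$$
so $x''=x'_{k+1}$. Consequently, for all large $k$,
$$|x_k'-x_k|\le\tfrac12|x'_{k+1}-x_{k+1}| .$$
These distances are bounded, so they vanish for large $k$.

Thus $(x_k,y_k)=(F^{p_k}\times G^{q_k})(a(s_0),b(s_0))$ lies on the graph of $\tau_k$. Step 3 and Lemma 2.1(i) finish the proof. ∎

*Proof of Theorem E.* Let $k$ be a countable algebraically closed field of definition. We may assume the open set is connected.

If $m\ge2$, Lemma 3.1(ii) gives a leaf $Y$ of $(f_m,a_m)$ that lies in no proper $k$-subvariety and on which $T_1\wedge\dots\wedge T_{m-1}\ne0$. By Lemma 3.2,
$$T_0\wedge T_2\wedge\dots\wedge T_{m-1}=c\,T_1\wedge T_2\wedge\dots\wedge T_{m-1}\ne0\quad\text{on }Y.$$
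The proper $k$-subvarieties cut out countably many proper analytic subsets of $Y$. So we can repeat the argument on $Y$ with $(f_{m-1},a_{m-1})$, and so on.

We reach a connected Riemann surface that lies in no proper $k$-subvariety and on which $T_0=c\,T_1\ne0$. One more application of Lemma 3.1(ii) gives a $k$-generic point $s_0$ of $S$ that is a leaf of $(f_1,a_1)$ on this surface, with aperiodic itinerary. Proposition 4.1 gives the conclusion at $s_0$. By §2.2, it holds over $\overline{\mathbb C(S)}$. ∎

## 5. Vanishing products of bifurcation currents

In this section $S$ is a smooth irreducible closed subvariety of $\mathbb A^N$, of dimension $m$. Put $\rho=1+\frac12\log(1+\|s\|^2)$ and $\omega=dd^c\rho$.

We assume that each marked family lifts to homogeneous coordinates over $\mathcal O(S)$. That is, $a^{(j)}=[P_j:Q_j]$, where $P_0,Q_0$ have no common zero, $(P_{j+1},Q_{j+1})=\tilde f(P_j,Q_j)$, and $\tilde f$ has invertible resultant. This holds for reduced systems, and it passes to smooth affine locally closed subvarieties.

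Fix a smooth projective compactification $X_0$ of $S$, with reduced boundary divisor $E$. A *model* is a smooth projective variety with a birational morphism to $X_0$ that is an isomorphism over $S$. We identify a divisor on a model with its pullbacks to higher models.

Call a current $R$ *admissible* if it is a bifurcation current, or the pullback of $\omega_{FS}$ by a morphism from $S$ to a projective space. Put $R^{(j)}=d^{-j}(a^{(j)})^*\omega_{FS}$ in the first case, and $R^{(j)}=R$ in the second. Each $R^{(j)}$ extends to a smooth semipositive form on some model. We use the same symbol for its nef class.

The first lemma is essentially due to Gauthier and Vigny [GV], whose cutoff argument we recall.

**Lemma 5.1.** *For admissible $R_1,\dots,R_m$, the intersection numbers $R_1^{(j_1)}\cdots R_m^{(j_m)}$ are bounded, and*
$$\lim_j R_1^{(j)}\cdots R_m^{(j)}=\int_SR_1\wedge\dots\wedge R_m .$$

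*Proof.* The resultant gives $\big|\log\|\tilde f(v)\|-d\log\|v\|\big|\le C\rho$. So $T-T^{(j)}=dd^cu_j$ with $|u_j|\le Cd^{-j}\rho$.

Let $\Theta$ be a product of $m-1$ factors with $\int\omega\wedge\Theta<\infty$. The compactly supported functions
$$\chi_t=\big(\max(\rho,2t)-\max(\rho,t)\big)/t$$
increase to $1$ as $t\to\infty$. The measure $dd^c\chi_t\wedge\Theta$ is supported in $\{\rho\le2t\}$. By Stokes' theorem, its total variation is at most $\frac2t\int\omega\wedge\Theta$. Integration by parts gives
$$\Big|\int\chi_t\,(T-T^{(j)})\wedge\Theta\Big|\le4Cd^{-j}\int\omega\wedge\Theta .$$

Let $t\to\infty$. In any mixed integral, a factor $T$ or $T^{(j)}$ can thus be bounded by $T^{(0)}+C'\omega$. By induction on the number of such factors, all mixed integrals are uniformly bounded. Replacing one factor at a time then gives the limit. ∎

Integration over a hypersurface corresponds to its strict transforms, which do not define a single class on any model. The next lemma deals with this.

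**Lemma 5.2.** *Let $m\geq2$ and let $Y\subset S$ be an irreducible hypersurface. There are divisors $Y_k$ on models such that, for all admissible $R_1,\dots,R_{m-1}$,*
$$\lim_k\lim_j\;R_1^{(j)}\cdots R_{m-1}^{(j)}\cdot Y_k=\int_YR_1\wedge\dots\wedge R_{m-1}.$$

*Proof.* Let $\overline Y$ be the closure of $Y$ in $X_0$. On a model $X$ with boundary components $E_v$, write
$$E=\sum e_vE_v,\qquad\overline Y=Y_X+\sum y_vE_v,$$
where $Y_X$ is the strict transform and $e_v\ge1$.

Take a model on which the ideal $\mathcal O(-\overline Y)+\mathcal O(-kE)$ becomes invertible. Let $Y_k$ be $\overline Y$ minus the divisor of that ideal. On this model and all higher ones,
$$Y_k=Y_X+\sum(y_v-ke_v)^+E_v=\overline Y-kE+\sum(ke_v-y_v)^+E_v. \tag{5.1}$$

Put $\Xi_j=R_1^{(j)}\cdots R_{m-1}^{(j)}$. For fixed $j$ and large $k$, the pushforward of $Y_k$ to a fixed model carrying $\Xi_j$ is the strict transform of $Y$. Then
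$$\Xi_j\cdot Y_k=\int_YR_1^{(j)}\wedge\dots\wedge R_{m-1}^{(j)}.$$
These integrals tend to the desired value, by Lemma 5.1 on a smooth affine open subset of $Y$. To exchange the two limits, it suffices to prove
$$|(\Xi_{j+1}-\Xi_j)\cdot Y_k|\le C2^{-j}\quad\text{with $C$ independent of $j$ and $k$.} \tag{5.2}$$

For a bifurcation current $T$, the class $T^{(j)}$ is represented on high models by $d^{-j}\sum\lambda_{j,v}E_v$, where $\lambda_{j,v}=-\min(\mathrm{ord}_{E_v}P_j,\mathrm{ord}_{E_v}Q_j)$. The coefficients of $\tilde f$ and the inverse of its resultant have poles bounded by a multiple of $E$. Hence $|\lambda_{j+1,v}-d\lambda_{j,v}|\le Ce_v$ on every model.

It follows that $\Xi_{j+1}-\Xi_j$ is a sum of at most $m-1$ terms of the form $(\sum\phi_vE_v)\cdot\Pi$. Here $|\phi_v|\le C2^{-j}e_v$, and $\Pi$ is a product of $m-2$ of the nef classes $R_i^{(j)},R_i^{(j+1)}$. So it is enough to bound $\sum e_v|w_v|$, where $w_v=E_v\cdot Y_k\cdot\Pi$.

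Fix a very ample $A$ on $X_0$ such that $A\pm\overline Y$ and $A-E$ are nef. If $y_v\le ke_v$, the first expression in (5.1) shows that $w_v\ge0$. If $y_v>ke_v$, the second expression shows that
$$w_v\ge E_v\cdot(\overline Y-kE)\cdot\Pi\ge-(k+1)\,E_v\cdot A\cdot\Pi ,$$
and in this case $(k+1)e_v\le2y_v$. So the negative parts satisfy
$$\sum e_vw_v^-\le2\sum y_v\,E_v\cdot A\cdot\Pi\le2\,\overline Y\cdot A\cdot\Pi .$$
Since $0\le Y_k\le\overline Y$, we also have
$$\sum e_vw_v=E\cdot Y_k\cdot\Pi\le A\cdot Y_k\cdot\Pi\le A\cdot\overline Y\cdot\Pi .$$
Therefore $\sum e_v|w_v|\le5\,A^2\cdot\Pi$. This is bounded by Lemma 5.1, which proves (5.2). ∎

**Lemma 5.3.** *Let $T_0,T_1$ be bifurcation currents, and let $\Theta$ be a product of $l\le m-2$ bifurcation currents. Suppose $T_0\wedge T_1\wedge\Theta=0$ and $T_1\wedge\Theta\ne0$. Then there is $c\ge0$ such that*
$$\int T_0\wedge\Theta\wedge R\wedge\omega^{m-l-2}=c\int T_1\wedge\Theta\wedge R\wedge\omega^{m-l-2}$$
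*whenever $R$ is admissible, or $R=[Y]$ for an irreducible hypersurface $Y$. If $T_0\wedge\Theta\ne0$, then $c>0$.*

*Proof.* On the real vector space with the admissible currents as basis, consider the symmetric form
$$q(R,R')=\int R\wedge R'\wedge\Theta\wedge\omega^{m-l-2}.$$
By Lemma 5.1, each Gram matrix of $q$ is a limit of intersection matrices against $m-2$ nef classes. By the Hodge index theorem, it has at most one positive eigenvalue.

We have $q(T_0,T_0)=q(T_0,T_1)=q(T_1,T_1)=0$ and $q(T_1,\omega)>0$. So the plane spanned by $T_1$ and $\omega$ has signature $(1,1)$, and $q$ is negative semidefinite on its orthogonal complement.

Put $c=q(T_0,\omega)/q(T_1,\omega)$. Then $T_0-cT_1$ is an isotropic vector in that complement, so it lies in the kernel of $q$. This proves the identity for admissible $R$, and the last assertion.

Each $Y_k$ of Lemma 5.2 is a difference of very ample classes, and these are represented by admissible forms. Apply the identity to them and let $k\to\infty$. This gives the case $R=[Y]$. ∎

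**Proposition 5.4.** *Let $(f_i,a_i)_{0\le i\le r}$ be a reduced system over $S$, with $m=\dim S>r\ge1$. Suppose that $T_0\wedge\dots\wedge T_r=0$, but that every product of $r$ distinct $T_i$ is nonzero. Then there are coordinate functions $a_{r+1},\dots,a_m$ on $S$ such that, with $f_j(z)=z^2$ for $j>r$:*

(i) *the measure $\mu_i=\bigwedge_{0\le j\le m,\ j\ne i}T_j$ is nonzero for each $0\le i\le r$;*

(ii) *the parameters at which all of $a_0,\dots,a_m$ are preperiodic are Zariski dense.*

*Proof.* Let $x$ run over the affine coordinates of the factors $\mathrm{Rat}_{d_i}\times\mathbb P^1$. The form $\sum_xx^*\omega_{FS}$ is Kähler on $S$. So if $\Xi\ne0$ is a product of fewer than $m$ bifurcation currents, then $\Xi\wedge x^*\omega_{FS}\ne0$ for some $x$.

Every class $T_{z^2,x}^{(j)}$ equals the class of $x^*\omega_{FS}$. By Lemma 5.1, $\Xi\wedge T_{z^2,x}\ne0$ as well. We can therefore choose $a_{r+1},\dots,a_m$ one after another so that $\mu_0\ne0$.

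(i) Fix $1\le i\le r$. For $r\le l\le m$ put $\Theta_l=\bigwedge_{1\le j\le l,\ j\ne i}T_j$. Then $T_0\wedge T_i\wedge\Theta_l=0$ and $T_i\wedge\Theta_l\ne0$. By hypothesis, $T_0\wedge\Theta_r\neq0$. If $l<m$ and $T_0\wedge\Theta_l\ne0$, then Lemma 5.3 with $R=T_{l+1}$ gives $T_0\wedge\Theta_{l+1}\ne0$. By induction, $\mu_i=T_0\wedge\Theta_m\ne0$.

(ii) By (i), the situation is symmetric in the indices $0,\dots,r$. Renumber them so that $a_m$ is a coordinate of $(f_0,a_0)$. Given a nonempty affine open set $Z_0$, apply Lemma 3.3 to $a_1,\dots,a_m$ to obtain $Z_0\supset\dots\supset Z_m$. We claim that
$$T_0\wedge T_{l+1}\wedge\dots\wedge T_r=0\quad\text{on }Z_l\qquad(0\le l\le r).$$

For $l=0$ this is the hypothesis. Assume it for some $l<r$. Apply Lemma 5.3 on $Z_l$ to the currents $T_0$ and $T_{l+1}$, with $\Theta=T_{l+2}\wedge\dots\wedge T_r$ and $Y$ the closure of $Z_{l+1}$. The right side of the identity is zero, because $a_{l+1}$ is preperiodic on $Y$. So the left side is zero, which is the claim for $l+1$.

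Thus $T_0=0$ on $Z_r$. On the other hand, $T_m\ne0$ on $Z_r$, so $a_m$ is nonconstant there. Hence $(f_0,a_0)$ is not isotrivial on $Z_r$. By (Q1), $a_0$ is preperiodic on $Z_r$. All of $a_0,\dots,a_m$ are therefore preperiodic at the point $Z_m$ of $Z_0$. ∎

## 6. Proof of Theorem C

Lemma 3.3 gives (2)⇒(1). For (2)⇒(3), reduce the subsystem indexed by $I$. The current $\bigwedge_{i\in I}T_i$ is then nonzero on a variety of dimension $\delta(I)$, so $\delta(I)\ge|I|$.

Over $\overline{\mathbb Q}$, the set in (1) is a union of subvarieties defined over $\overline{\mathbb Q}$. All the canonical heights vanish at their algebraic points. This gives (1)⇒(4).

### (4) implies (2)

Suppose (2) fails. Pass to a minimal subsystem whose currents have zero product, index it by $0,\dots,r$, and reduce it. It is still independent and satisfies (4). By minimality, $m=\dim S\ge r$.

If $r=0$, then $(f_0,a_0)$ is isotrivial by (Q1). Its canonical height is then constant, hence zero by (4). So $a_0$ is preperiodic, a contradiction.

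Let $r\ge1$. If $m>r$, enlarge the system by Proposition 5.4. In both cases $m=r$ and $m>r$, we now have $m+1$ marked families over $\overline{\mathbb Q}$ satisfying (4). The measures $\mu_i=\bigwedge_{j\ne i}T_j$ are nonzero for $i\le r$.

There are only countably many subvarieties over $\overline{\mathbb Q}$, so (4) yields a sequence $(s_k)$ as in (Q5). Since $T_i\wedge T_i=0$,
$$\Big(\sum_{i=0}^m t_iT_i\Big)^{\wedge m}=m!\,t_0\cdots t_m\sum_{i=0}^m t_i^{-1}\mu_i .$$
By (Q5), for all positive integers $t_i$ these measures are multiples of one probability measure. The vectors $(t_i^{-1})_i$ span $\mathbb R^{m+1}$. Hence $\mu_0,\dots,\mu_r$ are positive multiples of one another.

By Theorem E, the maps $f_0,\dots,f_r$ all have the same type. They are exceptional, since otherwise Theorem E would give a relation (R2).

After a generically finite base change, the groups $\mathbf G_i$ and the lifts $\tilde a=(\tilde a_0,\dots,\tilde a_r)$ are defined over $S$. Up to positive constants, $\hat h_{f_i}(a_i)$ is the Weil or Néron–Tate height of $\tilde a_i$. Likewise, $T_i$ is the pullback by $\tilde a_i$ of the Haar measure of the unit circle or of the Betti form. By independence, $\tilde a$ lies in no proper algebraic subgroup. There are three cases.

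- *Multiplicative type.* By (Q6), $\tilde a:S\to\mathbb G_m^{r+1}$ is dominant. So $T_0\wedge\dots\wedge T_r\ne0$.
- *Lattès type, $m=r$.* The first part of (Q7) gives $m\ge r+1$.
- *Lattès type, $m>r$.* By Proposition 5.4(ii), the parameters where $\tilde a$ is torsion are Zariski dense. The second part of (Q7) gives $T_0\wedge\dots\wedge T_r\ne0$.

Each case is a contradiction. So (4)⇒(2), and in particular (1)⇒(2) for systems over $\overline{\mathbb Q}$.

### (1) implies (2) over $\mathbb C$

Shrink $S$ and spread the system out. We obtain a smooth morphism $\mathcal S\to B$ of smooth irreducible affine $\overline{\mathbb Q}$-varieties, with irreducible fibres, and an independent system over $\mathcal S$ with homogeneous lifts. The given system is the fibre over a $\overline{\mathbb Q}$-generic point $b_0\in B(\mathbb C)$. We may assume there is an étale map $(x_1,\dots,x_t):B\to\mathbb A^t$.

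Choose non-exceptional maps $g_1,\dots,g_t\in\mathbb Q(z)$ whose degrees are distinct primes dividing no $d_i$. Adjoin the marked families $(g_j,x_j)$ to the system over $\mathcal S$. The enlarged system is independent, by the degree condition in Lemma 2.1(ii).

It also satisfies (1). Let $s\in S$ be a parameter at which all $a_i$ are preperiodic, and let $W_s\subset\mathcal S$ be its closure over $\overline{\mathbb Q}$. All $a_i$ are preperiodic on $W_s$, and $W_s$ dominates $\mathbb A^t$. So the points at which all $x_j$ are also preperiodic are dense in $W_s$. The union of the $W_s$ is dense in $\mathcal S$, since its closure is defined over $\overline{\mathbb Q}$ and contains $S$.

By the case already proved,
$$T_1\wedge\dots\wedge T_n\wedge T_{g_1,x_1}\wedge\dots\wedge T_{g_t,x_t}\ne0\quad\text{on }\mathcal S.$$
Apply Lemma 3.1(ii) successively to the $(g_j,x_j)$. Since $g_j$ is a constant family, $x_j$ is constant on each of its leaves. We obtain an open subset of a fibre $\mathcal S_b$ that lies in no proper $\overline{\mathbb Q}$-subvariety and on which $T_1\wedge\dots\wedge T_n\ne0$.

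The point $b$ is thus $\overline{\mathbb Q}$-generic, so an automorphism of $\mathbb C$ over $\overline{\mathbb Q}$ sends it to $b_0$. By Lemma 5.1, the mass
$$\int_{\mathcal S_b}T_1\wedge\dots\wedge T_n\wedge\omega^{\dim S-n}$$
is a limit of algebraic intersection numbers. It is therefore the same for $b$ and $b_0$. This proves (2).

### (3) implies (2)

Suppose (2) fails. Again pass to a reduced minimal subsystem with zero product, indexed by $0,\dots,r$. By (3), its base has dimension greater than $r$.

If $r=0$, the marked family is not isotrivial, so (Q1) contradicts independence. If $r\ge1$, Proposition 5.4(ii) shows that the subsystem satisfies (1). It then satisfies (2), a contradiction. ∎

## 7. Applications

### Proof of Theorem A

We may take $S$ smooth, and defined over $\overline{\mathbb Q}$ if $V$ is. If $f$ is exceptional, every critical point is preperiodic and all three statements hold. So assume $f$ is non-exceptional.

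By Lemma 2.1(ii), a set of critical points is independent exactly when none is preperiodic and no two are related. So (b) says that every independent set has at most $\dim V$ elements. Also, $\delta(I)=\dim V$ for every nonempty set $I$ of critical points.

If (a) or (c) holds, Theorem C gives $|I|\le\dim V$ for every independent set $I$. This is (b).

Assume (b), and let $I$ be a maximal independent set. It satisfies condition (3). So its members are simultaneously preperiodic on a Zariski dense set of parameters.

Any other non-preperiodic critical point $c_j$ is related to some $c_i$ with $i\in I$. Thus $(c_i,c_j)$ lies on a forward invariant curve, possibly reducible, that is finite over the first factor. After base change and shrinking, this holds at every parameter. Then $c_j(s)$ is preperiodic whenever $c_i(s)$ is. This proves (a).

Finally, (a)⇒(c) holds for the same reason as (1)⇒(4). ∎

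### Proof of Theorem B

Put $N=2d+2e$ and $W=\mathrm{Rat}_d\times\mathrm{Rat}_e$, so that $\dim W=N+2$. Let $\Sigma$ be the set of tuples $(f,g,x_1,\dots,x_N)$ in which the $x_i$ are distinct common preperiodic points of $f$ and $g$. It is invariant under $\mathrm{Aut}(\mathbb C)$ and under $\mathrm{PGL}_2$. It suffices to show that its projection to $W$ is not Zariski dense.

Suppose the projection is dense. Then some irreducible component $Z$ of the closure of $\Sigma$ dominates $W$. This component is defined over $\overline{\mathbb Q}$ and is $\mathrm{PGL}_2$-invariant. Write $\dim Z=N+2+q$.

The $2N$ marked families $(f,x_i)$ and $(g,x_i)$ over $Z_{\rm reg}$ are simultaneously preperiodic on a dense set. Their conjugacy classes are constant on the three-dimensional $\mathrm{PGL}_2$-orbits. So every subsystem has $\delta\le N+q-1$. We will find an independent subsystem with at least $N+q$ members, contradicting Theorem C.

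Renumber so that $x_1,\dots,x_q$ is a transcendence basis of $\overline{\mathbb Q}(Z)$ over $\overline{\mathbb Q}(W)$. Let $(F,G)\in W(\mathbb C)$ be $\overline{\mathbb Q}$-generic, and let $k$ be the algebraic closure of its field of definition. Choose $u,v,\xi_1,\dots,\xi_q\in\mathbb C$ algebraically independent over $k$. Over the field $K$ of complex Puiseux series in $t$, put
$$h(z)=v+\frac t{z-u}.$$

The pair $(F,h^{-1}Gh)$ is a $\overline{\mathbb Q}$-generic point of $W(K)$. The elements $u+\xi_it^{1/2}$ are algebraically independent over its field of definition. Since $K$ is algebraically closed, there is an embedding $\overline{\mathbb Q}(Z)\hookrightarrow K$ under which
$$f=F,\qquad g=h^{-1}Gh,\qquad x_i=u+\xi_it^{1/2}\quad(i\le q).$$

Put $y_i=h(x_i)$, so that $(g,x_i)$ is conjugate to $(G,y_i)$. Consider the reduction map $\mathbb P^1(K)\to\mathbb P^1(\mathbb C)$ at $t=0$, and let
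$$I=\{i:x_i\text{ reduces to }u\},\qquad I'=\{i:y_i\text{ reduces to }v\}.$$
Every index lies in $I$ or $I'$, and the indices $1,\dots,q$ lie in both. Hence $|I|+|I'|\ge N+q$.

We claim that the pairs $(F,x_i)_{i\in I}$ and $(G,y_i)_{i\in I'}$ form an independent system. The maps $F$ and $G$ are non-exceptional, so (R3) does not arise. Their preperiodic points lie in $\mathbb P^1(k)$, while $u,v\notin k$. This excludes (R1).

A curve $C$ giving a relation (R2) is defined over $k$, by Lemma 2.1(ii). So it contains the reduction of each of its $K$-points.

- If $(x_i,y_j)\in C$ with $i\in I$ and $j\in I'$, then $(u,v)\in C$. This contradicts the algebraic independence of $u$ and $v$.
- If $(x_i,x_j)\in C$ with $i\ne j$ in $I$, then $(u,u)\in C$. As $u$ is transcendental over $k$, the curve $C$ is the diagonal. So $x_i=x_j$, which is false.
- Two indices of $I'$ are treated in the same way.

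The system is therefore independent, which is the desired contradiction. ∎

### Proof of Corollary D

By [DM26a], only the "only if" direction remains. Regard the coordinates $a_1,\dots,a_n$ as marked points over $S=\mathcal X_{\rm reg}$, and let $I$ index a maximal independent subsystem. Theorem C gives $\bigwedge_{i\in I}T_i\ne0$. Hence $\hat T_\Phi^{\wedge|I|}\wedge[\mathcal X]\ne0$, and it suffices to show that $r\le|I|$.

For each $j\notin I$, choose a relation among the indices in $I\cup\{j\}$. It defines a hypersurface in $(\mathbb P^1)^n$ over $\overline{\mathbb C(B)}$. Delete the finitely many coordinate values omitted by the maps $\pi_i$ that occur in this relation. On what remains of the hypersurface, the coordinates in $I$ determine the $j$-th coordinate up to finitely many choices. Moreover, the $j$-th coordinate is preperiodic whenever they are.

Take a component through $(a_1,\dots,a_n)$ of the intersection of these $n-|I|$ hypersurfaces. It has dimension $|I|$ and dominates $(\mathbb P^1)^I$. So its preperiodic points are Zariski dense. Together with its Galois conjugates, it defines a special subvariety containing $\mathcal X$. Thus $r\le|I|$. ∎
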